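\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,a4,amssymb,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{Superrigidity of degrees for birational actions of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every birational action of an irreducible higher rank lattice on a variety of dimension $d$, the growth of all degrees is governed by $d$ linear forms on a Cartan subspace of the ambient Lie group. There is no restriction on the dimension, on the characteristic, or on the lattice.
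\end{abstract}
\maketitle

\section{Result and context}

Let $X$ be an integral projective variety of dimension $d\ge 2$ over an algebraically closed field of arbitrary characteristic, with an ample divisor $L$. For $f\in\Bir(X)$ and $0\le i\le d$, the $i$th {\bf degree} and the $i$th {\bf dynamical degree} of $f$ are
\[\deg_i(f)=\big((f^*L)^i\cdot L^{d-i}\big),\qquad \lambda_i(f)=\lim_{n\to\infty}\deg_i(f^n)^{1/n}.\]
The intersection is computed on the graph of $f$. The limit exists and is invariant under birational conjugation \cite{DS2,Tr,Da}.

Let $G$ be a connected semisimple linear Lie group without compact factors, of real rank $\ge 2$. By {\bf higher rank lattice} we mean an irreducible lattice in such a group, cocompact or not. Fix a Cartan decomposition $G=K\exp(\fa^+)K$, where $\fa^+$ is a closed Weyl chamber in a Cartan subspace $\fa$, and let $W$ be the Weyl group. The {\bf Cartan projection} $\kappa(g)\in\fa^+$ is defined by $g\in K\exp(\kappa(g))K$, and the {\bf Jordan projection} is $\nu(g)=\lim\kappa(g^n)/n$. In $\SL_n(\R)$, they list the logarithms of the singular values and of the moduli of the eigenvalues, respectively.

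The following is an analogue, for birational actions, of Margulis' superrigidity theorem.

\begin{thm}\label{main}
Let $\Gamma\subset G$ be a higher rank lattice and $\Gamma\to\Bir(X)$ a homomorphism. There are linear forms $\chi_1,\dots,\chi_d$ on $\fa$, with sum zero and permuted by $W$, such that for every $i$, as $\gamma\to\infty$ in $\Gamma$,
\[\log\deg_i(\gamma)=\max_{|I|=i}\;\sum_{j\in I}\chi_j(\kappa(\gamma))+o(\|\kappa(\gamma)\|).\]
\end{thm}

\begin{rem}\label{examples}
A representation $\pi:G\to\SL_d(\R)$ mapping $\Gamma$ into $\SL_d(\Z)$ gives a monomial action on $\mathbb{P}^d$. Then the $\chi_j$ are the weights of $\pi$ (see \cite{FW}), and the main term is $\log\|\Lambda^i\pi(\gamma)\|+O(1)$. For the corresponding action on the $d$th power of an elliptic curve, the $\chi_j$ are twice the weights. The theorem says that the degrees of an arbitrary action obey a formula of the same shape.
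\end{rem}

Applying the theorem to the powers of an element removes the error term.

\begin{cor}\label{dyn}
For every $\gamma\in\Gamma$, the ratios $\lambda_i(\gamma)/\lambda_{i-1}(\gamma)$, $1\le i\le d$, are the numbers $\exp\chi_j(\nu(\gamma))$ in decreasing order. In particular, the dynamical degrees of $\gamma$ only depend on its conjugacy class in $G$.\qed
\end{cor}

For $G$ simple, let $w(G)$ be the least cardinality of a nonzero $W$-orbit in $\fa^*$. It is given by the restricted root system:
\[\begin{array}{c|ccccccc}
 &A_r&B_r,C_r,BC_r,D_r&G_2&F_4&E_6&E_7&E_8\\ \hline
w(G)&r+1&2r&6&24&27&56&240\end{array}\]

\begin{cor}\label{dichotomy}
If $G$ is simple, exactly one of the following holds.
\begin{enumerate}
\item We have $\log\deg_i(\gamma)=o(\|\kappa(\gamma)\|)$ for all $i$, and all dynamical degrees of all elements of $\Gamma$ are equal to $1$.
\item For $0<i<d$, the function $\log\deg_i$ is comparable to the word length of $\Gamma$, up to multiplicative and additive constants, and $\lambda_i(\gamma)>1$ whenever $\nu(\gamma)\neq 0$. Moreover $d\ge w(G)$.
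\end{enumerate}
In particular, (1) holds as soon as the powers of one element of infinite order of $\Gamma$ have bounded degree.
\end{cor}

The bound $d\ge w(G)$ is attained by the monomial actions of $\SL_n(\Z)$, $\mathrm{Sp}_{2n}(\Z)$, $E_6(\Z)$ and $E_7(\Z)$ given by their smallest representations.

These results belong to Zimmer's program (see \cite{BFH} for its differentiable side). A group of automorphisms of a projective variety acts linearly on cohomology, and Margulis' theorem \cite{M} can be applied to this representation; this is the starting point of Cantat and Zeghib \cite{CZ}. Birational maps do not act in this way, and their dynamical degrees can even be transcendental \cite{BDJK}. Following \cite{CC}, Cornulier \cite{Co} and Lonjou--Urech \cite{LU} proved that birational actions of groups with Property FW can be regularized. However, the resulting model cannot in general be chosen projective, and it does not control degrees.

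For surfaces, birational actions of higher rank lattices are understood through the work of D\'eserti \cite{De}, Cantat \cite{Ca}, Cantat--Cornulier \cite{CC} and Zhao \cite{Z}. A central tool there is the action of $\Bir(X)$ on an infinite-dimensional hyperbolic space. In higher dimension and characteristic zero, Cantat and Xie \cite{CX} used $p$-adic analysis to treat the case when $d$ is at most the rank, for lattices with the congruence subgroup property. Theorem \ref{main} holds for every $d$, and uses neither that property nor Property T.

The proof has three parts. First, we deduce from the Hodge index theorem that the asymptotic cone of the space of big and nef classes has convexity properties similar to those of a Euclidean building. Second, we study flats in this cone. Each of them carries $d$ linear forms, and a flat with a bounded hole satisfies a Hartogs-type lemma. Third, exponential mixing shows that every flat of $G$, once perturbed by an exponentially small amount, looks generic outside a bounded hole. The formula is then carried from a generic flat to an arbitrary one along a chain of flats, consecutive ones sharing a line.

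\begin{rem}
Several ideas come from elsewhere. That intersection numbers tropicalize to valuated matroids is due to Br\"and\'en and Huh \cite{BH}, and the inequalities \eqref{R} below are those defining the hives of Knutson and Tao \cite{KT}. Lemma \ref{mid} is a tropical relative of Xie's recursive inequalities \cite{X}. For commuting automorphisms of K\"ahler manifolds, characters controlling degrees appear in the work of Dinh and Sibony \cite{DS1}. Propagating information through centralizers is Margulis' method, and asymptotic cones were applied to actions of lattices by Haettel \cite{H}.
\end{rem}

\begin{rem}
Theorem \ref{main} describes degrees; it does not classify actions up to conjugation. We do not prove that the $\chi_j$ come from the weights of a representation, nor that degrees are bounded when all $\chi_j$ vanish.
\end{rem}

\section{Mixed degrees, the asymptotic cone, and a restatement}\label{s_setup}

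Endow $G$ with a left-invariant, right-$K$-invariant Riemannian distance, and write $|g|=\dist(1,g)$. We normalize it so that $|\exp v|=\|v\|$ for $v\in\fa$. Write $M=\Gamma\backslash G$, with its invariant probability measure. By Lubotzky, Mozes and Raghunathan \cite{LMR}, the word distance on $\Gamma$ is bi-Lipschitz equivalent to the restriction of $\dist$.

\subsection*{Mixed degrees}
Let $\cC_0$ be the set of nonzero finitely supported functions $x:\Gamma\to\R_{\ge 0}$. Write $\delta_\gamma$ for the Dirac function at $\gamma$. We view $x$ as the class $\sum x(\gamma)(\gamma^{-1})^*L$, which is big and nef on any projective birational model of $X$ resolving the maps involved. This gives an intersection product $(x_1\cdots x_d)>0$ on $\cC_0$. It is symmetric, multilinear, and invariant under left translation by $\Gamma$, and
\[\big(\delta_1^{\,d-i}\cdot\delta_\gamma^{\,i}\big)=\deg_{d-i}(\gamma).\]
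The letters $E,E',\Omega$ denote lists, of the length required by the context, and $y^k$ stands for $k$ copies of $y$.

\begin{lem}\label{hodge}
There is a constant $c\ge 1$ such that, in $\cC_0$,
\begin{equation}\label{four}
(x\cdot z\cdot\Omega)(y\cdot w\cdot\Omega)\le c\max\big\{(x\cdot y\cdot\Omega)(z\cdot w\cdot\Omega),\,(x\cdot w\cdot\Omega)(y\cdot z\cdot\Omega)\big\}.
\end{equation}
Moreover, if $E$ has length $d-i$ and $E'$ has length $i$, then
\begin{equation}\label{rect}
(E\cdot E')(y^d)\le c^{d^2}(E\cdot y^i)(y^{d-i}\cdot E').
\end{equation}
\end{lem}
\begin{proof}
By the Hodge index theorem, the form $(\alpha,\beta)\mapsto(\alpha\cdot\beta\cdot\Omega)$ has at most one positive eigenvalue. (For very ample classes in $\Omega$, restrict to a complete intersection surface; then pass to the limit.) Divide the span of $x,y,z,w$ by the kernel of the restricted form, and rescale these four classes to have square $1$. They become points of a real hyperbolic space of dimension $\le 3$, and their products are the hyperbolic cosines of their distances. So \eqref{four} is Gromov's four-point condition for this space.

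Write $E=(x_1,\dots,x_{d-i})$ and $E'=(z_1,\dots,z_i)$, and put
\[h(a,b)=\log(x_1\cdots x_a\cdot z_1\cdots z_b\cdot y^{d-a-b}).\]
Taking $w=y$ in \eqref{four} gives
\[h(a+1,b+1)+h(a,b)\le h(a+1,b)+h(a,b+1)+\log c.\]
Summing over $0\le a<d-i$ and $0\le b<i$ yields \eqref{rect}.
\end{proof}

This is all the algebraic geometry that we use. Apply \eqref{rect} with $i=1$, $y=\delta_\gamma$ and $E'=\delta_{\gamma\sigma}$, for $\sigma$ in a finite symmetric generating set. It shows that $\log(\delta_{\gamma_1}\cdots\delta_{\gamma_d})$ is Lipschitz in each $\gamma_j$ for the word distance. Hence it is Lipschitz for $\dist$, say with constant $b_0$.

Let $\cC$ be the set of nonzero functions $x:\Gamma\to\R_{\ge 0}$ with $\sum x(\gamma)e^{b_0|\gamma|}<\infty$. The product extends to $\cC$ as a convergent series, and Lemma \ref{hodge} remains true by passing to the limit. The formula
\[\rho(x,y)=\sup_{\Omega\in\cC^{d-1}}\big|\log(x\cdot\Omega)-\log(y\cdot\Omega)\big|\]
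defines a $\Gamma$-invariant pseudo-distance on $\cC$. It is finite, because $(x\cdot\Omega)/(\delta_1\cdot\Omega)$ lies between the two numbers $\sum x(\gamma)e^{\pm b_0|\gamma|}$.

Since $\Gamma$ has at most exponential growth, we can fix $b_1$ such that the functions $\gamma\mapsto e^{-b_1\dist(g,\gamma)}$, for $g\in G$, belong to $\cC$. Let $L_g$ be the multiple of this function satisfying $(L_g^d)=1$. The map $g\mapsto L_g$ is $\Gamma$-equivariant and $2b_1$-Lipschitz from $G$ to $(\cC,\rho)$. Define
\[F_i(g,h)=\log\big(L_g^{d-i}\cdot L_h^i\big).\]
This function is Lipschitz on $G\times G$, is $\Gamma$-invariant, and vanishes on the diagonal. By \eqref{rect}, it satisfies the triangle inequality up to an additive constant. Since $\rho(L_\gamma,\delta_\gamma)$ does not depend on $\gamma\in\Gamma$, we have
\begin{equation}\label{Fdeg}
F_i(1,\gamma)=\log\deg_{d-i}(\gamma)+O(1).
\end{equation}

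\subsection*{Generic growth}
For nonzero $v\in\fa$, the element $\exp v$ acts ergodically on $M$, by Moore's theorem. By Kingman's theorem, there is a number $\Phi_i(v)$ such that
\[\frac1tF_i(g,g\exp(tv))\to\Phi_i(v)\quad\text{in }L^1(M),\quad\text{as }t\to+\infty.\]
Put $\Phi_i(0)=0$. Then $\Phi_i$ is Lipschitz and positively homogeneous. The invariance of the measure under $\exp\fa$ gives $\Phi_{d-i}(v)=\Phi_i(-v)$. Its invariance under the normalizer of $\fa$ in $K$ shows that $\Phi_i$ is $W$-invariant. Theorem \ref{main} will be deduced from the following statement.

\begin{thm}\label{restate}
\begin{enumerate}
\item There are linear forms $\xi_1,\dots,\xi_d$ on $\fa$ such that, for all $i$ and $v$, the number $\Phi_i(v)$ is the sum of the $i$ largest among the $\xi_j(v)$.
\item As $\gamma\to\infty$ in $\Gamma$, we have $F_i(1,\gamma)=\Phi_i(\kappa(\gamma))+o(\|\kappa(\gamma)\|)$.
\end{enumerate}
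\end{thm}

\subsection*{The asymptotic cone}
Fix a sequence $t_n\to+\infty$ and a nonprincipal ultrafilter $\omega$. Let $T$ be the set of sequences $(x_n)$ in $\cC$ with $\rho(x_n,L_1)=O(t_n)$. We endow it with the distance $\lim_\omega\rho(x_n,y_n)/t_n$, and identify points at distance zero. For elements of $T$ and $s\in\R$, define
\[[x_1,\dots,x_d]=\lim_\omega\frac{\log(x_{1,n}\cdots x_{d,n})}{t_n},\qquad x\vee y=(x_n+y_n),\qquad x\langle s\rangle=(e^{st_n}x_n).\]
The bracket is symmetric and $1$-Lipschitz in each variable, and
\[[x\vee y,\Omega]=\max\{[x,\Omega],[y,\Omega]\},\qquad [x\langle s\rangle,\Omega]=[x,\Omega]+s.\]
The constant of Lemma \ref{hodge} disappears in the limit. Thus the maximum of the three numbers
\begin{equation}\label{P}
[x,z,\Omega]+[y,w,\Omega],\quad [x,y,\Omega]+[z,w,\Omega],\quad [x,w,\Omega]+[y,z,\Omega]
\end{equation}
is attained at least twice, and we have
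\begin{align}
[x,z,\Omega]+[y,y,\Omega]&\le[x,y,\Omega]+[y,z,\Omega],\label{R}\\
[E,E']+[y^d]&\le[E,y^i]+[y^{d-i},E'].\label{Tr}
\end{align}

Let $T_0=\{x\in T:[x^d]=0\}$. For $x,y\in T_0$, put $\varphi_i(x,y)=[x^{d-i},y^i]$. The family $(\varphi_i)$ plays the role of a vector-valued distance. Indeed $\varphi_i(x,y)=\varphi_{d-i}(y,x)$, and each $\varphi_i$ satisfies the triangle inequality, by \eqref{Tr}. By \eqref{R}, the sequence $i\mapsto\varphi_i(x,y)$ is concave. Therefore it can be recovered from the numbers
\[V_s(x,y)=\big[(x\vee y\langle s\rangle)^d\big]=\max_i\big(\varphi_i(x,y)+is\big)\]
by the formula
\begin{equation}\label{leg}
\varphi_i(x,y)=\min_{s\in\R}\big(V_s(x,y)-is\big).
\end{equation}

\section{The first step: a convexity lemma}

For $x,y,z\in T_0$, we say that $y$ is a {\bf midpoint} of $x$ and $z$ if
\[\varphi_i(x,y)=\varphi_i(y,z)=\tfrac12\varphi_i(x,z)\quad\text{for all }i.\]
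For $x,y,z\in T$, we say that the triple $(x,y,z)$ is {\bf convex} if $2[y,\Omega]\le[x,\Omega]+[z,\Omega]$ for all $\Omega\in T^{d-1}$.

\begin{lem}\label{mid}
\begin{enumerate}
\item If $y$ is a midpoint of $x$ and $z$, then $(x,y,z)$ is convex.
\item If $(x,y,z)$ is convex, then $2[y^m,E]\le[x^m,E]+[z^m,E]$ for all $m\le d$ and all $E\in T^{d-m}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $\varphi_i=\varphi_i(x,y)$ and $h(a,b)=[x^a,y^{d-a-b},z^b]$. For $a+b\le d-2$, \eqref{R} gives
\[h(a+1,b+1)+h(a,b)\le h(a+1,b)+h(a,b+1).\]
The sum of these inequalities over $a<d-i$ and $b<i$ is the triangle inequality for $\varphi_i$, which is an equality by assumption. Each of them occurs in such a sum, so all of them are equalities. Since $h(0,0)=0$, it follows that
\[h(a,b)=h(a,0)+h(0,b)=\varphi_{d-a}+\varphi_b\qquad(a+b\le d).\]
In particular, $2h(a,b)=h(a+1,b)+h(a,b+1)$ when $a+b=d-1$. For $s\in\R$, put $J=x\langle s\rangle\vee z\langle -s\rangle$. Then
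\begin{align*}
[y,J^{d-1}]&=\max_{a+b=d-1}\big(h(a,b)+(a-b)s\big)\\
&\le\max_{a+b=d}\big(h(a,b)+(a-b)s\big)=[J^d].
\end{align*}
By \eqref{Tr}, we have $[y,\Omega]+[J^d]\le[y,J^{d-1}]+[J,\Omega]$ for every $\Omega$. Hence
\[[y,\Omega]\le[J,\Omega]=\max\{[x,\Omega]+s,\,[z,\Omega]-s\}.\]
It remains to choose $s$ so that the last two terms are equal.

(2) We have
\[[y^m,E]-[x^m,E]=\sum_{j=0}^{m-1}\big([y,y^j,x^{m-1-j},E]-[x,y^j,x^{m-1-j},E]\big).\]
By \eqref{R}, a difference $[y,\Omega]-[x,\Omega]$ does not decrease when an entry $y$ of $\Omega$ is replaced by $z$. So, with $\Omega_j=(z^j,x^{m-1-j},E)$, the $j$th term is at most $[y,\Omega_j]-[x,\Omega_j]$. By convexity of the triple, this is at most $\frac12([z,\Omega_j]-[x,\Omega_j])$. These last numbers add up to $\frac12([z^m,E]-[x^m,E])$.
\end{proof}

\begin{cor}\label{conv}
Let $y$ be a midpoint of $x$ and $z$, and $y'$ a midpoint of $x'$ and $z'$. Then $2V_s(y,y')\le V_s(x,x')+V_s(z,z')$ for all $s$. If moreover $\varphi_i(x,x')=\varphi_i(z,z')$ for all $i$, then $\varphi_i(y,y')\le\varphi_i(x,x')$ for all $i$.
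\end{cor}
\begin{proof}
Both triples are convex, and hence so is
\[\big(x\vee x'\langle s\rangle,\;y\vee y'\langle s\rangle,\;z\vee z'\langle s\rangle\big).\]
Apply Lemma \ref{mid}(2) with $m=d$, and then \eqref{leg}.
\end{proof}

\section{The second step: flats}

A map $f$ from a subset of $\fa$ to $T_0$ is called {\bf $\Phi$-isometric} if $\varphi_i(f(p),f(q))=\Phi_i(q-p)$ for all $i$ and all $p,q$ in its domain. Such a map sends midpoints to midpoints.

\begin{prop}\label{forms}
If there exists a Lipschitz $\Phi$-isometric map $f:\fa\to T_0$, then Theorem \ref{restate}(1) holds.
\end{prop}
\begin{proof}
For $e=(e_1,\dots,e_d)\in T^d$ and $y\in T_0$, put
\[u_k(y)=[y^k,e_{k+1},\dots,e_d]\quad(0\le k\le d),\qquad H^e=(u_k-u_{k-1})_{1\le k\le d}.\]
The map $H^e:T_0\to\R^d$ is Lipschitz; it is an analogue of the Iwasawa projection attached to a flag.

Let $t\mapsto y(t)$ be a Lipschitz path in $T_0$, and let $e,\tilde e\in T^d$. We claim that, for almost every $t$, the derivatives of $H^e(y(t))$ and $H^{\tilde e}(y(t))$ agree up to a permutation of coordinates.

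One passes from $e$ to $\tilde e$ by finitely many moves, each of which changes the first entry or exchanges two consecutive entries. The first kind of move only adds a constant to $H^e$. So assume that $\tilde e$ is obtained by exchanging $a=e_k$ and $b=e_{k+1}$, and put $E=(e_{k+2},\dots,e_d)$. The only change is that $u_k(y)=[y^k,b,E]$ becomes $\tilde u_k(y)=[y^k,a,E]$. By \eqref{R}, the function
\[\Theta=u_k+\tilde u_k-u_{k-1}-u_{k+1}\]
is nonnegative. Consider a time $t$ at which all these functions are differentiable along the path, and write $y=y(t)$.

If $\Theta(y)=0$, then the derivative of $\Theta$ vanishes at $t$. This means that the derivatives of $H^e$ and $H^{\tilde e}$ differ by the exchange of the coordinates $k$ and $k+1$.

Suppose that $\Theta(y)>0$, and let $z$ be close to $y$. For $0\le j<k$, put $\Omega_j=(y^{k-1-j},z^j,E)$. The two numbers
\[[a,y,\Omega_j]+[b,z,\Omega_j],\qquad [a,z,\Omega_j]+[b,y,\Omega_j]\]
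are close to $(u_k+\tilde u_k)(y)$, while $[a,b,\Omega_j]+[y,z,\Omega_j]$ is close to the smaller number $(u_{k-1}+u_{k+1})(y)$. By \eqref{P}, the first two are equal, that is,
\[[a,y,\Omega_j]-[b,y,\Omega_j]=[a,z,\Omega_j]-[b,z,\Omega_j].\]
Chaining these equalities for $j=0,\dots,k-1$, we get $(\tilde u_k-u_k)(y)=(\tilde u_k-u_k)(z)$. So $H^e-H^{\tilde e}$ is constant near $y$. The claim is proved.

Write $\mu(v)=(\Phi_k(v)-\Phi_{k-1}(v))_{1\le k\le d}$; its coordinates are nonincreasing, by concavity. For $\tilde e=(f(p),\dots,f(p))$ and $t>0$, we have $H^{\tilde e}(f(p+tv))=t\mu(v)$. Fix any $e$. By the claim and Fubini's theorem, for each $v$, the derivative of $H^e\circ f$ in the direction $v$ is a permutation of $\mu(v)$ at almost every point of $\fa$.

By Rademacher's theorem, there is a point at which $H^e\circ f$ is differentiable, and at which this holds for all $v$ in a countable dense set. Let $(\xi_1,\dots,\xi_d)$ be the differential at this point. By continuity, $\mu(v)$ is the decreasing rearrangement of $(\xi_j(v))$ for every $v$.
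\end{proof}

\begin{defn}
A {\bf flat with a hole} is a Lipschitz map $f:\fa\to T_0$ that is $\Phi$-isometric on a neighborhood of each point outside some bounded set. A point $y\in T_0$ {\bf fits $f$ at $p\in\fa$} if $\varphi_i(y,f(q))=\Phi_i(q-p)$ for all $i$ and all $q$ outside some bounded set.
\end{defn}

A priori, $f(p)$ need not fit $f$ at $p$ when $p$ lies in the hole. The next lemma uses $\dim\fa\ge 2$.

\begin{lem}\label{hartogs}
Let $f$ be a flat with a hole.
\begin{enumerate}
\item The map $f$ is $\Phi$-isometric on the complement of a bounded set.
\item Let $v\in\fa$ be nonzero. Then $y$ fits $f$ at $p$ if and only if $y$ is a midpoint of $f(p-tv)$ and $f(p+tv)$ for all large $t$.
\item If $y$ fits $f$ at $p$ and $y'$ fits $f$ at $p'$, then $\varphi_i(y,y')=\Phi_i(p'-p)$ for all $i$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $B$ be a closed ball of radius $R$, centered at $0$, outside of which $f$ is locally $\Phi$-isometric.

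(1) Consider a segment $[p,p+v]$ disjoint from $B$. By Lemma \ref{mid}, the continuous function $t\mapsto\varphi_i(f(p),f(p+tv))$ is locally convex, hence convex on $[0,1]$. It equals $t\Phi_i(v)$ for small $t$, so it is at least $t\Phi_i(v)$ everywhere. Subdividing the segment gives the reverse inequality. Thus $f$ is $\Phi$-isometric on every segment disjoint from $B$.

Let $p,q$ have norm $>2R$, and choose a $2$-dimensional linear subspace containing them. In this plane, a line through $p$ meeting $B$ makes an angle $<\pi/6$ with $\R p$, and similarly for $q$. So there is $v\neq 0$ such that both lines $p+\R v$ and $q+\R v$ miss $B$. The function $t\mapsto V_s(f(p+tv),f(q+tv))$ is convex by Corollary \ref{conv}, and bounded because $f$ is Lipschitz. Hence it is constant. By \eqref{leg}, $\varphi_i(f(p+tv),f(q+tv))$ is constant too. For large $t$ the segment $[p+tv,q+tv]$ misses $B$, so this constant is $\Phi_i(q-p)$.

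(2) The direct implication follows from (1) and the identity $\Phi_{d-i}(v)=\Phi_i(-v)$. For the converse, let $q$ be at distance $>2R+\|p\|$ from the line $p+\R v$, and put $q'=2p-q$. All points of the lines $q+\R v$ and $q'+\R v$ have norm $>2R$. So $f(q)$ is a midpoint of $f(q-tv)$ and $f(q+tv)$. For large $t$, we also have
\[\varphi_i\big(f(p\pm tv),f(q\pm tv)\big)=\Phi_i(q-p).\]
Corollary \ref{conv} gives $\varphi_i(y,f(q))\le\Phi_i(q-p)$. In the same way, $\varphi_i(f(q'),y)\le\Phi_i(q-p)$. Since $\varphi_i(f(q'),f(q))=2\Phi_i(q-p)$, the triangle inequality forces equality in both.

Hence the required formula holds outside a tube around $p+\R v$. In particular, if $v'$ is not parallel to $v$, then $y$ is a midpoint of $f(p-tv')$ and $f(p+tv')$ for large $t$. Repeating the argument, the formula also holds outside a tube around $p+\R v'$. The two tubes have bounded intersection.

(3) For $v\neq 0$ and large $t$, the point $y$ is a midpoint of the points $f(p\mp tv)$, and $y'$ is a midpoint of the points $f(p'\mp tv)$. So $\varphi_i(y,y')\le\Phi_i(p'-p)$, by Corollary \ref{conv}. If $p=p'$, this is an equality, since $\varphi_i\ge 0$ by concavity. Otherwise put $q=p-t(p'-p)$ with $t$ large. Then
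\[(t+1)\Phi_i(p'-p)=\varphi_i(f(q),y')\le t\Phi_i(p'-p)+\varphi_i(y,y'),\]
which is the reverse inequality.
\end{proof}

\section{Mixing and random flats}

The {\bf flat of a sequence} $(a_n)$ in $G$, with $|a_n|=O(t_n)$, is the Lipschitz map
\[\fa\to T_0,\qquad p\mapsto\big(L_{a_n\exp(t_np)}\big)_n.\]
Its failure to be $\Phi$-isometric is measured by
\[\Delta(g,t)=\frac1t\max_{i}\;\max_{\|p\|,\|q\|\le t}\big|F_i(g\exp p,g\exp q)-\Phi_i(q-p)\big|.\]
The $\Delta(\cdot,t)$ are uniformly bounded continuous functions on $M$. For fixed $p,q$, the function $F_i(g\exp(tp),g\exp(tq))/t$ tends to $\Phi_i(q-p)$ in $L^1(M)$, by invariance of the measure. It is also Lipschitz in $(p,q)$, uniformly in $g$ and $t$. Using finite nets of the unit ball, we deduce that
\begin{equation}\label{gen}
\int_M\Delta(x,t)\,dx\to 0\quad\text{as }t\to+\infty.
\end{equation}

For a smooth function $\psi$ on $M$, let $\|\psi\|_\ell$ be the largest supremum norm of its derivatives of order $\le\ell$ along a fixed basis of left-invariant vector fields. We need the following classical result.

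\begin{thm}[Exponential mixing]\label{mixing}
There are $\ell$, $C$ and $\eta>0$ such that, for all smooth functions $\psi,\psi'$ on $M$ with bounded derivatives and all $v\in\fa$,
\[\Big|\int_M\psi(x)\psi'(x\exp v)\,dx-\int_M\psi\int_M\psi'\Big|\le Ce^{-\eta\|v\|}\|\psi\|_\ell\|\psi'\|_\ell.\]
\end{thm}

This follows from the strong spectral gap of $L^2(M)$, see \cite[\S3]{KM}. The gap holds for every irreducible lattice when $G$ has no compact factors; see the introduction of \cite{KS}.

Fix $c_0>0$ such that conjugation by $\exp v$ is $e^{c_0\|v\|}$-Lipschitz on $G$ for all $v\in\fa$. Let $\beta_n$ be a smooth probability density on $G$, supported in the ball $\{|h|\le e^{-c_0t_n}\}$, whose derivatives of order $\le\ell$ are bounded by $e^{O(t_n)}$. Then
\begin{equation}\label{small}
\dist(gh\exp v,g\exp v)\le 1\qquad(g\in G,\ h\in\mathrm{supp}\,\beta_n,\ \|v\|\le t_n).
\end{equation}

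We call a sequence $(g_n)$ of random elements of $G$ {\bf diffuse} if $|g_n|=O(t_n)$ uniformly, and the law of $\Gamma g_n$ has a smooth density $\psi_n$ with $\|\psi_n\|_\ell\le e^{O(t_n)}$. For instance, $(k_nh_n)$ is diffuse if $k_n\in K$ is deterministic and $h_n$ has density $\beta_n$. If $(g_n)$ is diffuse and $(z_n)$ is deterministic with $|z_n|=O(t_n)$, then $(g_nz_n)$ is diffuse, because $\mathrm{Ad}(z_n)^{\pm1}$ has norm $e^{O(t_n)}$.

\begin{lem}\label{far}
If $(g_n)$ is diffuse, there is $R$ such that $\Ex\,\Delta(g_n\exp(t_np),t_n)\to 0$ for every $p\in\fa$ with $\|p\|>R$.
\end{lem}
\begin{proof}
Put $\psi'_n(x)=\int_G\Delta(xh,t_n)\beta_n(h)\,dh$. By \eqref{small}, this function differs from $\Delta(\cdot,t_n)$ by $O(1/t_n)$, uniformly on $M$. Its integral tends to $0$ by \eqref{gen}. Since $\Delta$ is bounded, $\|\psi'_n\|_\ell\le e^{O(t_n)}$. By Theorem \ref{mixing}, there is $C'$, independent of $p$, such that
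\[\Ex\,\psi'_n\big(\Gamma g_n\exp(t_np)\big)\le\int_M\psi'_n+Ce^{(C'-\eta\|p\|)t_n}.\]
Take $R=C'/\eta$.
\end{proof}

\begin{prop}\label{chain}
Let $(g_n)$ be diffuse, with $\Gamma g_n$ taking values in a fixed compact subset of $M$. There are continuous functions $Z_n\ge 0$ on $G$, with $\Ex\,Z_n(g_n)\to 0$, having the following property. If $(a_n)$ is a sequence in $G$ with $|a_n|=O(t_n)$ and $Z_n(a_n)\to 0$, then its flat $f$ is a flat with a hole, and $f(0)$ fits $f$ at $0$.
\end{prop}
\begin{proof}
Choose a basis $Y_1,\dots,Y_m$ of the Lie algebra of $G$, each $Y_j$ lying in a restricted root space or in the centralizer of $\fa$. Since $\dim\fa\ge 2$, each $Y_j$ commutes with some nonzero $w_j\in\fa$. The products $z_1\cdots z_m$, with $z_j\in\exp([-1,1]Y_j)$, cover a compact neighborhood $U$ of $1$.

Put $\Delta_n^*=\sum_{l\ge 1}2^{-l}\Delta(\cdot,lt_n)$. Its integral over $M$ tends to $0$, by \eqref{gen}. For $x$ in a fixed compact subset of $M$, the integral $\int_U\Delta^*_n(xu)\,du$ is at most a constant times $\int_M\Delta_n^*$. By Fubini's theorem, there are deterministic elements $u_n\in U$ with $\Ex\,\Delta_n^*(g_nu_n)\to 0$. Write $u_n=z_{1,n}\cdots z_{m,n}$ as above, and put $u_{j,n}=z_{1,n}\cdots z_{j,n}$ for $0\le j\le m$.

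The $m+1$ sequences $(g_nu_{j,n})_n$ are diffuse. Take $R$ as in Lemma \ref{far} for all of them, and a dense sequence $(p_l)_{l\ge 1}$ in $\{\|p\|>R\}$. Define
\[Z_n(g)=\Delta_n^*(gu_n)+\sum_{j=0}^m\sum_{l\ge 1}2^{-l}\Delta\big(gu_{j,n}\exp(t_np_l),t_n\big).\]
By dominated convergence, $\Ex\,Z_n(g_n)\to 0$.

Suppose that $Z_n(a_n)\to 0$, and let $f_j$ be the flat of $(a_nu_{j,n})_n$; thus $f_0=f$. Each $f_j$ is $\Phi$-isometric on the unit ball around each $p_l$, so it is a flat with a hole. The first term of $Z_n$ shows that $f_m$ is $\Phi$-isometric on all of $\fa$. Since $z_{j,n}$ is bounded and commutes with $\exp(\R w_j)$, the maps $f_{j-1}$ and $f_j$ coincide on the line $\R w_j$. In particular, the point $y=f_j(0)$ does not depend on $j$.

Clearly $y$ fits $f_m$ at $0$. If $y$ fits $f_j$ at $0$, then Lemma \ref{hartogs}(2), applied to $f_j$ and to $f_{j-1}$ with $v=w_j$, shows that $y$ fits $f_{j-1}$ at $0$. By descending induction, $y$ fits $f$ at $0$.
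\end{proof}

\section{The proof}

\begin{proof}[Proof of Theorem \ref{restate}]
(1) Take $t_n=n$. Since $\int_M\Delta_n^*\to 0$, there is a bounded sequence $(a_n)$ in $G$ with $\Delta_n^*(a_n)\to 0$. Its flat is $\Phi$-isometric on $\fa$, so Proposition \ref{forms} applies.

(2) Suppose the contrary. Then there are $i$, $\varepsilon>0$ and $\gamma_n\in\Gamma$ such that, writing $v_n=\kappa(\gamma_n)$ and $t_n=\|v_n\|$, we have $t_n\to\infty$ and
\begin{equation}\label{contra}
|F_i(1,\gamma_n)-\Phi_i(v_n)|\ge\varepsilon t_n.
\end{equation}
Form the cone $T$ with this sequence $(t_n)$, and put $v=\lim_\omega v_n/t_n$.

Write $\gamma_n=k_n\exp(v_n)k_n'$ with $k_n,k'_n\in K$, and let $h_n$ be random with density $\beta_n$. The sequences $g_n=k_nh_n$ and $g'_n=g_n\exp(v_n)$ are diffuse. The first one stays at bounded distance from $1$. By \eqref{small}, the second one stays at bounded distance from $\gamma_n$. So Proposition \ref{chain} applies to both, and provides functions $Z_n$ and $Z'_n$. Choose $a_n$ in the support of the law of $g_n$ such that
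\[Z_n(a_n)+Z'_n(a_n\exp v_n)\le\Ex\big(Z_n(g_n)+Z'_n(g'_n)\big).\]
The right-hand side tends to $0$.

Let $f$ be the flat of $(a_n)$. The flat of $(a_n\exp v_n)$ is $p\mapsto f(p+v)$. Hence $f$ is a flat with a hole, $f(0)$ fits $f$ at $0$, and $f(v)$ fits $f$ at $v$. By Lemma \ref{hartogs}(3), we get $\varphi_i(f(0),f(v))=\Phi_i(v)$. But $f(0)$ is represented by the constant sequence $L_1$, and $f(v)$ by the sequence $(L_{\gamma_n})$. So $\lim_\omega F_i(1,\gamma_n)/t_n=\Phi_i(v)$, which contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\chi_j=-\xi_j$. By \eqref{Fdeg} and Theorem \ref{restate}(2), up to an error $o(\|\kappa(\gamma)\|)$, the number $\log\deg_i(\gamma)$ is equal to $\Phi_{d-i}(\kappa(\gamma))=\Phi_i(-\kappa(\gamma))$. By Theorem \ref{restate}(1), this is the sum of the $i$ largest $\chi_j(\kappa(\gamma))$.

The forms have sum zero because $\Phi_d=0$. Since every $\Phi_i$ is $W$-invariant, so is the polynomial $\prod_j(\tau-\chi_j(v))$ in $(\tau,v)\in\R\times\fa$. By unique factorization, $W$ permutes the $\chi_j$, with their multiplicities.
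\end{proof}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
If all $\chi_j$ vanish, then (1) holds. Otherwise they include a nonzero $W$-orbit, so $d\ge w(G)$. They also span $\fa^*$, on which $W$ acts irreducibly. Thus, for $v\neq 0$, the numbers $\chi_j(v)$ have sum zero and do not all vanish. So for $0<i<d$, the sum of the $i$ largest of them is positive, and hence comparable to $\|v\|$. Now (2) follows from Theorem \ref{main}, Corollary \ref{dyn} and \cite{LMR}.
\end{proof}

\end{document}
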